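\documentclass[11pt]{article}
\usepackage{amsmath,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\numberwithin{equation}{section}
\newcommand{\proof}{\noindent{\sc Proof.}\quad}
\newcommand{\qed}{\hfill$\Box$\vskip.2cm}
\newcommand{\R}{\mathbb{R}}
\newcommand{\pO}{\partial\Omega}
\newcommand{\io}{\int_\Omega}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\sL}{\mathsf{L}}
\newcommand{\sD}{\mathsf{D}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cT}{\mathcal{T}}

\begin{document}
\title{Non-uniqueness after blow-up in a three-dimensional chemotaxis-haptotaxis system}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
\noindent We consider the no-flux problem for
\[
\left\{\begin{array}{ll}
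u_t=\Delta u-\chi\nabla\cdot(u\nabla v)-\xi\nabla\cdot(u\nabla w)+\mu u(1-u-w), &\qquad x\in\Omega,\ t>0,\\[1mm]
v_t=\Delta v-v+u, &\qquad x\in\Omega,\ t>0,\\[1mm]
w_t=-vw, &\qquad x\in\Omega,\ t>0,
\end{array}\right.
\]
in an arbitrary smoothly bounded domain $\Omega\subset\R^3$. In the plane, smooth data are known to determine a unique global bounded solution. We prove that in three dimensions they need not even determine the solution. If $\mu/\chi>0$ is below an absolute constant, there are smooth positive initial data from which a continuum of global weak solutions emanates. These solutions coincide and are classical up to a finite time, blow up at a single point, become bounded again at once, and then differ. For each smooth $w_0$, such data $(u_0,v_0)$ are dense among nonnegative pairs in $L^q\times W^{1,2q}$ for $1\le q<3/2$. The result includes the fully parabolic Keller-Segel system with logistic source.
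\end{abstract}

\section{Introduction}

\subsection{Chemotaxis-haptotaxis model}
This paper is concerned with the system
\begin{equation}\label{sys}
\left\{\begin{array}{ll}
u_t=\Delta u-\chi\nabla\cdot(u\nabla v)-\xi\nabla\cdot(u\nabla w)+\mu u(1-u-w), &\qquad x\in\Omega,\ t>0,\\[1mm]
v_t=\Delta v-v+u, &\qquad x\in\Omega,\ t>0,\\[1mm]
w_t=-vw, &\qquad x\in\Omega,\ t>0,
\end{array}\right.
\end{equation}
in a bounded domain $\Omega\subset\R^n$ with smooth boundary, where $\chi,\mu>0$ and $\xi\ge0$. It is supplemented by
\begin{equation}\label{bc}
\partial_\nu u-\chi u\partial_\nu v-\xi u\partial_\nu w=\partial_\nu v=0\quad\mbox{on }\pO,
\qquad (u,v,w)(\cdot,0)=(u_0,v_0,w_0).
\end{equation}
The system goes back to Chaplain and Lolas \cite{CL05,CL06}. Tumor cells of density $u$ secrete an enzyme $v$, which destroys the immobile tissue $w$. The cells move up the gradients of both $v$ and $w$, and their growth is limited by crowding. The physical case is $n=3$.

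\subsection{Previous related works on well-posedness and blow-up}
For $w\equiv0$, (\ref{sys}) is the {\it Keller-Segel system with logistic source}. Its solutions are bounded if $n=2$ \cite{OTYM}, and in convex domains if $\mu>n\chi/4$ \cite{W10,Jiang}. Without damping, blow-up occurs for a dense set of radial data when $n\ge3$ \cite{W13}. For arbitrary $\mu>0$, Lankeit \cite{Lan} constructed global weak solutions. Blow-up in spite of quadratic damping has been found in parabolic-elliptic simplifications, by Fuest \cite{Fu} for $n\ge5$ and by Liu, Wang and Zhou \cite{LWZ} in $\R^3$. For the fully parabolic system it is listed as open in \cite{TZK}.

For the {\it full system} (\ref{sys}), Tao \cite{Tao} proved that if $n=2$, then for all positive parameters there is a unique global classical solution, and that it is bounded. He left the three-dimensional problem open. Cao \cite{Cao} obtained the same conclusion for $n=3$ when $\mu/\chi$ is large; see \cite{CX} for a recent account of further results.

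For $n=3$ and small $\mu/\chi$ one is left with weak solutions, and it is natural to ask whether they still define a deterministic evolution. In the undamped planar parabolic-elliptic Keller-Segel system, measure-valued continuations beyond blow-up depend on the regularization, through the dynamics of their Dirac masses \cite{LSV}. Quadratic damping excludes such masses, because it keeps $u$ in $L^2$ in space-time. For the supercritical scalar equation $u_t=\Delta u+u^p$, solutions that are singular at just one instant are known \cite{GV}, and their continuation may be non-unique \cite{FM}. We know of no non-uniqueness result for (\ref{sys}), with or without haptotaxis.

\subsection{Main results}
By a {\it global weak solution} of (\ref{sys})-(\ref{bc}) we mean a triple of nonnegative functions such that, for every finite $t_0>0$,
\begin{equation}\label{class}
\begin{array}{l}
u\ln u\in L^\infty((0,t_0);L^1(\Omega)),\quad u^2\ln(1+u)\in L^1(\Omega\times(0,t_0)),\quad \sqrt u\in L^2((0,t_0);W^{1,2}(\Omega)),\\[1mm]
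v\in L^\infty((0,t_0);W^{1,2}(\Omega))\cap L^2((0,t_0);W^{2,2}(\Omega)),\quad w\in L^\infty((0,t_0);W^{2,2}(\Omega)),
\end{array}
\end{equation}
such that $w=w_0\exp(-\int_0^tv)$, and such that for all $\varphi\in C_0^\infty(\bar\Omega\times[0,\infty))$
\begin{align*}
-\iint u\varphi_t-\io u_0\varphi(\cdot,0)&=\iint(-\nabla u+\chi u\nabla v+\xi u\nabla w)\cdot\nabla\varphi+\mu\iint u(1-u-w)\varphi,\\
-\iint v\varphi_t-\io v_0\varphi(\cdot,0)&=-\iint\nabla v\cdot\nabla\varphi+\iint(u-v)\varphi .
\end{align*}
The class (\ref{class}) is the one given by the entropy estimates, and global weak solutions exist for every $\mu>0$ (Lemma \ref{lem_weak}). Our initial data will be perturbations of arbitrary functions
\begin{equation}\label{init}
u_*,v_*,w_0\in C^\infty(\bar\Omega),\qquad u_*>0,\ v_*>0,\ w_0\ge0\ \mbox{ in }\bar\Omega,\qquad
\partial_\nu u_*=\partial_\nu v_*=\partial_\nu w_0=0\ \mbox{ on }\pO .
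\end{equation}

\begin{theo}\label{theo1}
There is an absolute constant $m_0>0$ with the following property. Let $n=3$, $\xi\ge0$ and $0<\mu\le m_0\chi$. Assume (\ref{init}), and let $x_0\in\Omega$, $q\in[1,\frac32)$ and $\varepsilon>0$. Then there exist $T\in(0,\varepsilon)$ and positive $u_0,v_0\in C^\infty(\bar\Omega)$, equal to $u_*,v_*$ outside a compact subset of $\Omega\cap B_\varepsilon(x_0)$ and satisfying
\begin{equation}\label{close}
\|u_0-u_*\|_{L^q(\Omega)}+\|v_0-v_*\|_{W^{1,2q}(\Omega)}<\varepsilon,
\end{equation}
for which (\ref{sys})-(\ref{bc}) has a family of global weak solutions $(u_\tau,v_\tau,w_\tau)$, $\tau\in[-1,1]$, such that:
\begin{itemize}
\item[(i)] On $\bar\Omega\times[0,T)$ the solutions all coincide.
\item[(ii)] The functions $u_\tau(\cdot,2T)$, $\tau\in[-1,1]$, are pairwise distinct.
\item[(iii)] On $\bar\Omega\times[0,2T]$ each solution is classical outside the segment $\{x_0\}\times[T,2T]$, and $u_\tau$, $\nabla u_\tau$, $v_\tau$, $\nabla v_\tau$, $D^2v_\tau$ are continuous outside the point $(x_0,T)$. With $\rho=|x-x_0|+|t-T|^{1/2}$ and some $C>0$, we have there
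\begin{equation}\label{bounds}
\frac{1}{C\rho^2}\le u_\tau\le\frac{C}{\rho^2},\qquad
\rho^3|\nabla u_\tau|+\rho|\nabla v_\tau|+\rho^2|D^2v_\tau|+\rho^2|\partial_tv_\tau|+|\nabla w_\tau|\le C .
\end{equation}
\end{itemize}
\end{theo}

Thus for $n=3$ and small $\mu/\chi$, Tao's theorem loses not only boundedness but also uniqueness, once solutions are continued. By \cite{Tao,Cao}, neither the restriction on the dimension nor a restriction on $\mu/\chi$ can be dropped. The choice $w_0\equiv0$ gives the same result for the logistic Keller-Segel system.

The non-uniqueness is not caused by an overly weak notion of solution. Since $\rho^{-k}$ is locally integrable in space-time for $k<5$, (\ref{bounds}) shows that the usual balance laws for $\io u$, $\io u\ln u$ and $\io|\nabla v|^2$ hold as equalities across the time $T$. They therefore cannot select one of the continuations. We do not compute $m_0$, and we do not claim that the phenomenon persists under all small smooth perturbations of the data.

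\subsection{Approaches used in the paper}
In Section 2 we construct self-similar solutions of the scale-invariant part of (\ref{sys}), for negative and for positive times, which have the same trace at time zero. They arise by matching a concentrated steady state to the singular one. This method is known for the parabolic-elliptic system \cite{HMV,NWZ}, and the resulting multiplicity of forward solutions is known for the scalar equation \cite{SW}. Here the linearized matching problem has order four. We verify its non-degeneracy by a Phragm\'en-Lindel\"of argument (Lemma \ref{lem_nondeg}).

That an unstable forward self-similar solution should generate non-uniqueness is the idea of Jia and \v Sver\'ak \cite{JS}; see also \cite{ABC}. We obtain the instability from an index argument (Lemma \ref{lem_mode}). We then invert the linearization in a full space-time neighborhood of the singularity, treating that point as a conical point in the spirit of Kondrat'ev \cite{Kon} (Lemma \ref{lem_inv}). This needs no knowledge of the spectrum. It replaces a stability analysis such as that of \cite{CZ}, and it connects smooth data to the unstable forward solution.

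Section 4 restores the boundary, the tissue and the lower-order terms by inner-outer gluing, as in \cite{DPW,ABC2}. The time integral in the formula for $\nabla w$, an obstacle in \cite{Tao}, is helpful here: it keeps $\nabla w$ bounded through the singularity.

\section{Self-similar solutions before and after the singular time}
Put $m=\mu/\chi$. In Sections 2--4 we write $u,v$ for $\chi u,\chi v$, so that (\ref{sys}) becomes
\begin{equation}\label{sys2}
u_t=\Delta u-\nabla\cdot(u\nabla v)-mu^2-\xi\nabla\cdot(u\nabla w)+\mu u(1-w),\qquad v_t=\Delta v+u-v,\qquad w_t=-\frac{vw}{\chi}.
\end{equation}
The singularity is placed at $(x,t)=(0,0)$. The scale-invariant part of (\ref{sys2}) is
\begin{equation}\label{lead}
u_t=\Delta u-\nabla\cdot(u\nabla v)-mu^2,\qquad v_t=\Delta v+u,\qquad x\in\R^3 .
\end{equation}

\subsection{The profile equations}
Let $\sigma=1$ for $t<0$ (the {\it backward} case) and $\sigma=-1$ for $t>0$ (the {\it forward} case). We look for solutions
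\begin{equation}\label{ss}
\bar u=\frac{U(r)}{|t|},\qquad \bar v=V(r)-\frac B2\ln|t|,\qquad r=\frac{|x|}{\sqrt{|t|}} .
\end{equation}
Inserting this in (\ref{lead}) and integrating once from the origin gives
\begin{equation}\label{volt}
\begin{aligned}
U'&=UV'+\frac\sigma2rU+\frac1{r^2}\int_0^r\Big(mU^2-\frac\sigma2U\Big)s^2ds,\qquad U(0)=\lambda^{-2},\\
V'&=\frac1{r^2}\int_0^r\Big(\frac\sigma2(sV'+B)-U\Big)s^2ds ,
\end{aligned}
\end{equation}
where $\lambda>0$ is a parameter. This Volterra system for $(U,V')$ has a unique local solution, which depends smoothly on $(\lambda,B,m,\sigma)$, also for real $\sigma$. By elliptic regularity it defines smooth radial functions. We call a global solution with $U>0$ a {\it profile with limits $(A,B)$} if $A>0$ and
\[
r^2U=A+O(r^{-2}),\qquad -rV'=B+O(r^{-2})\qquad\mbox{as }r\to\infty .
\]
We normalize $V$ by $V(r)+B\ln r\to0$. Then $(\bar u,\bar v)\to(A|x|^{-2},-B\ln|x|)$ as $t\to0$.

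Set $z=\sigma r^2/2$, let a dot denote $r\frac{d}{dr}$, and define
\[
a=r^2U,\qquad b=-rV',\qquad M=\frac1r\int_0^r(U-2\sigma mU^2)s^2ds .
\]
Then (\ref{volt}) turns into
\[
\dot a=a(2-b)+z(a-M),\qquad \dot b=a-b+z(b-B),\qquad \dot M=a-M-\frac{ma^2}{z}.
\]
For $m=0$, the singular steady state is $a=b=M=B=2$. The vector $Y=(y_1,y_2,y_3,y_4)=(a-M,\,b-B,\,M-2,\,B-2)$ satisfies
\begin{equation}\label{Y}
\dot Y=(\sL+z\sD)Y+\cN,\qquad
\sL=\begin{pmatrix}-1&-2&0&-2\\1&-1&1&-1\\1&0&0&0\\0&0&0&0\end{pmatrix},\qquad \sD=\operatorname{diag}(1,1,0,0),
\end{equation}
where $\cN=-(y_1+y_3)(y_2+y_4)e_1+\frac mz(2+y_1+y_3)^2(e_1-e_3)$. Its linearization at $Y=0$, $m=0$ is
\begin{equation}\label{lin}
\dot Y=(\sL+z\sD)Y .
\end{equation}

\begin{lem}\label{lem_out}
(i) Let $\sigma=1$. For $(A,B,m)$ near $(2,2,0)$, (\ref{Y}) has a solution on $[1,\infty)$ with
\[
Y^{\rm out}(r;A,B,m)=(0,0,A-2,B-2)+O(r^{-2}).
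\]
It depends smoothly on $(A,B,m)$ in $L^\infty(1,\infty)$ and vanishes at $(2,2,0)$. At that point, $\partial_AY^{\rm out}=e_3+O(r^{-2})$ and $\partial_BY^{\rm out}=e_4+O(r^{-2})$ solve (\ref{lin}). We denote their span by $E_\infty$.

(ii) Let $\sigma=-1$. If $Y(1)$ and $m$ are small, the solution of (\ref{Y}) exists on $[1,\infty)$, depends smoothly on $(Y(1),m)$ in $L^\infty(1,\infty)$, and equals $(0,0,y_3(\infty),y_4)+O(r^{-2})$. For solutions of (\ref{lin}) the limit $\ell(Y)=y_3(\infty)$ exists as well. For all large $r_0$ we have $|\ell(Y)|\le Cr_0|Y(r_0)|$, and $\ell(Y)\ne0$ if $Y(r_0)=e_3$.
\end{lem}
\proof
Write $f=\sL Y+\cN$ and regard the constant $y_4$ as a parameter. On $[r_0,\infty)$, with $j=1,2$, we solve
\[
y_j(r)=-\int_r^\infty e^{(r^2-s^2)/4}f_j\frac{ds}s,\qquad y_3(r)=A-2-\int_r^\infty f_3\frac{ds}s
\]
if $\sigma=1$, and
\[
y_j(r)=e^{(r_0^2-r^2)/4}y_j(r_0)+\int_{r_0}^re^{(s^2-r^2)/4}f_j\frac{ds}s,\qquad y_3(r)=y_3(r_0)+\int_{r_0}^rf_3\frac{ds}s
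\]
if $\sigma=-1$. We use the norm $\sup_{r\ge r_0}(r|y_1|+r|y_2|+|y_3|)$. Both exponential kernels have integral $O(r^{-2})$ with respect to $ds/s$, and $f_3=y_1-ma^2/z$. Hence on the unit ball the integral terms have norm and Lipschitz constant $O(1/r_0)$. For large $r_0$ the contraction principle gives solutions depending smoothly on the parameters. Inserting them in the equations gives the remainders $O(r^{-2})$. The same argument applies to (\ref{lin}), where it yields the bound on $\ell$, and $\ell(Y)=1+O(1/r_0)$ if $Y(r_0)=e_3$. The interval $[1,r_0]$ is covered by smooth dependence near the zero solution.
\qed

\subsection{Non-degeneracy of the matching problem}
The characteristic polynomial of $\sL$ is $\beta(\beta+1)(\beta^2+\beta+2)$. Its roots are $0$, $-1$, $\gamma$ and $\bar\gamma$, where
\[
\gamma=-\tfrac12+i\omega,\qquad\omega=\tfrac{\sqrt7}2 .
\]
No two roots differ by a nonzero even integer. So for each root $\beta$, Frobenius' method gives a solution $Y_\beta=r^\beta P_\beta(z)$ of (\ref{lin}), where $P_\beta$ is entire and $P_\beta(0)$ is a corresponding eigenvector. We take $P_0(0)=(0,-1,0,1)$. The other three solutions have $y_4=0$. Put
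\[
E_{\rm osc}=\{\re(cY_\gamma):c\in\mathbb C\},\qquad E_0=E_{\rm osc}\oplus\R Y_0 .
\]
Likewise, the adjoint system $\dot Z=-(\sL^T+z\sD)Z$ has a real solution $Z=rQ(z)$ with $Q$ entire and $Q(0)\ne0$. For solutions $Y$ of (\ref{lin}), $Z\cdot Y$ is constant. Letting $r\to0$, we find
\begin{equation}\label{ann}
E_0=\{Y:Z\cdot Y=0\},\qquad E_{\rm osc}=\{Y:Z\cdot Y=0,\ y_4=0\}.
\end{equation}

\begin{lem}\label{lem_PL}
Let $\mathsf K$ be a matrix, $\Pi$ an orthogonal projection and $\epsilon=\pm1$. Let $P\not\equiv0$ be an entire solution of $2zP'=(\mathsf K+\epsilon z\Pi)P$ that grows at most polynomially on the ray $\epsilon z>0$. Then $P$ is a polynomial. If $k$ is its degree, its leading coefficient lies in $\ker\Pi$ and is an eigenvector of $(I-\Pi)\mathsf K|_{\ker\Pi}$ with eigenvalue $2k$.
\end{lem}
\proof
We may assume $\epsilon=1$. Along each ray from the origin, $|z|\frac{d}{d|z|}|P|^2\le(C+(\re z)_+)|P|^2$. So $P$ is of exponential type and grows polynomially in $\{\re z\le0\}$. By the Phragm\'en-Lindel\"of principle it also grows polynomially in the two remaining quadrants. Hence it is a polynomial. The last assertion follows by comparing the coefficients of $z^{k+1}$ and $z^k$.
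\qed

\begin{lem}\label{lem_nondeg}
If $\sigma=1$, then $Y_0\notin E_\infty$ and $E_\infty\not\subset E_0$. If $\sigma=-1$, then $\ell$ does not vanish identically on $E_{\rm osc}$.
\end{lem}
\proof
Suppose $\sigma=1$ and $Y_0\in E_\infty$. Then Lemma \ref{lem_PL} applies to $P_0$ with $\mathsf K=\sL$ and $\Pi=\sD$. The lower right $2\times2$ block of $\sL$ is zero, so $k=0$ and $P_0(0)\in\ker\sD$. This is false.

Suppose next that $\sigma=1$ and $E_\infty\subset E_0$. By (\ref{ann}), $Z(r)$ is orthogonal to $e_3+O(r^{-2})$ and to $e_4+O(r^{-2})$. Thus $|(I-\sD)Z|\le Cr^{-2}|Z|$, and the adjoint equation gives
\[
\tfrac12r\tfrac d{dr}|Z|^2\le(C-z)|Z|^2\qquad\mbox{for }r\ge1 .
\]
Therefore $P=e^{z/2}Q$ grows polynomially for $z>0$. It solves $2zP'=(-\sL^T-I+z(I-\sD))P$. The upper left block of $-\sL^T-I$ has the eigenvalues $\pm i\sqrt2$, which contradicts Lemma \ref{lem_PL}.

Finally, let $\sigma=-1$ and suppose that $\ell=0$ on $E_{\rm osc}$. By (\ref{ann}), $\ell(Y)=c_1Z\cdot Y+c_2y_4$. Testing with $Y(r_0)=e_3$ shows $c_1\ne0$. The bound on $\ell$ in Lemma \ref{lem_out} then gives $|Z(r_0)|\le Cr_0$ for all large $r_0$. So Lemma \ref{lem_PL} applies to $Q$ with $\epsilon=-1$, $\Pi=\sD$ and $\mathsf K=-\sL^T-I$. The lower right block of this matrix is $-I$, so $2k=-1$, a contradiction.
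\qed

\subsection{Matching}
Let $Y^{\rm in}(r;\lambda,B,m)$ be the solution of (\ref{Y}) that comes from (\ref{volt}).

\begin{lem}\label{lem_in}
There is $c_*\in\mathbb C\setminus\{0\}$ such that the following holds for $\sigma=\pm1$, uniformly for $d$ in bounded sets. If $m=0$, $B=2+\lambda^{1/2}d$ and $\lambda$ is small, the solution of (\ref{volt}) exists on $[0,1]$ with $U>0$. Moreover, as $\lambda\to0$,
\begin{align}
Y^{\rm in}(1;\lambda,2+\lambda^{1/2}d,0)&=\re\big(c_*\lambda^{-\gamma}Y_\gamma(1)\big)+\lambda^{1/2}d\,Y_0(1)+o(\lambda^{1/2}),\label{in1}\\
\lambda\partial_\lambda Y^{\rm in}(1;\lambda,2,0)&=\re\big(-\gamma c_*\lambda^{-\gamma}Y_\gamma(1)\big)+o(\lambda^{1/2}).\label{in2}
\end{align}
\end{lem}
\proof
First consider (\ref{volt}) with $\sigma=m=0$ and $\lambda=1$. Then $U>0$, $M=b$ and
\[
\dot a=a(2-b),\qquad\dot b=a-b .
\]
The function $a-2\ln a+\frac12(b-2)^2$ has derivative $-(b-2)^2$. Hence the solution is global, and it tends to $(2,2)$ by LaSalle's principle. This point is a focus with eigenvalues $\gamma,\bar\gamma$, and the solution is not constant. By Poincar\'e's linearization theorem, $Y_*=(a-b,b-2,b-2,0)$ satisfies
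\begin{equation}\label{star}
Y_*(r)=\re(c_*r^\gamma P_\gamma(0))+O(r^{-1}),\qquad \dot Y_*(r)=\re(\gamma c_*r^\gamma P_\gamma(0))+O(r^{-1})
\end{equation}
as $r\to\infty$, with some $c_*\ne0$.

Now let $Y=Y^{\rm in}$. The pair $(\lambda^2U(\lambda\,\cdot),V(\lambda\,\cdot))$ solves (\ref{volt}) with central value $1$ and with $\sigma\lambda^2$ in place of $\sigma$. So for fixed $L>1$ and $\lambda\to0$ we have $U>0$ on $[0,L\lambda]$ and $Y(L\lambda)\to Y_*(L)$. When $B=2$, we also have $(\lambda\partial_\lambda Y)(L\lambda)\to-\dot Y_*(L)$. Define
\[
W(r)=Y(r)-\re(c_*\lambda^{-\gamma}Y_\gamma(r))-\lambda^{1/2}d\,Y_0(r).
\]
Its fourth component vanishes. By (\ref{star}), $|W(L\lambda)|\le C/L$ for $\lambda<\lambda_0(L)$. Here and below $C$ is independent of $L$ and $\lambda$.

The Frobenius basis shows that on $\{y_4=0\}$ the propagator of (\ref{lin}) from $s$ to $r$ has norm at most $C(s/r)^{1/2}$, for $0<s\le r\le1$. Since $|\cN|\le C|Y|^2$,
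\[
|W(r)|\le C\Big(\frac\lambda r\Big)^{1/2}L^{-1/2}+C\int_{L\lambda}^r\Big(\frac sr\Big)^{1/2}|Y(s)|^2\frac{ds}s .
\]
As long as $|W(s)|\le(\lambda/s)^{1/2}$, we have $|Y(s)|\le C(\lambda/s)^{1/2}$, and the right-hand side is at most $CL^{-1/2}(\lambda/r)^{1/2}$. For large $L$, a continuity argument therefore gives
\[
|W(r)|\le CL^{-1/2}(\lambda/r)^{1/2},\qquad |Y(r)|\le C(\lambda/r)^{1/2}\qquad\mbox{on }[L\lambda,1].
\]
In particular $a>0$ there. As $L$ is arbitrarily large, (\ref{in1}) follows.

For $B=2$, the function $\lambda\partial_\lambda Y$ has vanishing fourth component and solves (\ref{lin}) up to a term bounded by $C(\lambda/r)^{1/2}|\lambda\partial_\lambda Y|$. The same argument, starting from the second part of (\ref{star}), gives (\ref{in2}).
\qed

\begin{lem}\label{lem_back}
For every $\eta>0$ there is $m_1>0$ such that for each $m\in[0,m_1]$ there exists a backward profile whose limits satisfy $|A-2|+|B-2|<\eta$.
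\end{lem}
\proof
For $k\in\mathbb N$ and $(\vartheta,d,A_1,B_1)\in\R^4$, put $\lambda=e^{-(\vartheta+2\pi k)/\omega}$. Then $\lambda^{-\gamma}=\lambda^{1/2}e^{i\vartheta}$. Define
\[
F_{k,m}=\lambda^{-1/2}\Big\{Y^{\rm in}(1;\lambda,2+\lambda^{1/2}d,m)-Y^{\rm out}(1;2+\lambda^{1/2}A_1,2+\lambda^{1/2}B_1,m)\Big\}.
\]
By Lemmata \ref{lem_out} and \ref{lem_in}, $F_{k,0}$ converges locally uniformly, as $k\to\infty$, to
\[
F=\re(c_*e^{i\vartheta}Y_\gamma(1))+d\,Y_0(1)-A_1\partial_AY^{\rm out}(1)-B_1\partial_BY^{\rm out}(1).
\]
By Lemma \ref{lem_nondeg}, $E_\infty+\R Y_0$ is a hyperplane in the solution space of (\ref{lin}). It does not contain $E_{\rm osc}$, since otherwise it would equal $E_0$. A linear form with this hyperplane as its kernel thus maps $F$ to $c_1\cos(\vartheta-\vartheta_1)$ with $c_1\ne0$. At a zero of the cosine, the other three variables are uniquely determined by $F=0$, and the resulting zero of $F$ is non-degenerate.

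Take a small closed ball around this zero. By Brouwer's degree, $F_{k,m}$ has a zero in the ball if we first fix $k$ large and then take $m$ small. This zero yields a global solution of (\ref{volt}) with the required asymptotics and with $|A-2|+|B-2|\le C\lambda^{1/2}<\eta$. For small $m$, the function $U$ is positive on $[0,1]$ by Lemma \ref{lem_in} and continuity. It is positive on $[1,\infty)$ because $Y^{\rm out}$ is small.
\qed

\begin{lem}\label{lem_forw}
There is $\eta_0>0$ such that whenever $|A-2|+|B-2|+|m|<\eta_0$, there are $0<\lambda_1<\lambda_2$ with the following properties. For each $\lambda\in[\lambda_1,\lambda_2]$, (\ref{volt}) defines a forward profile $(U_\lambda,V_\lambda)$ with limits $(\mathcal A(\lambda),B)$. The map $\lambda\mapsto((1+r^2)U_\lambda,(1+r)V_\lambda')$ is $C^1$ in $L^\infty(0,\infty)$, and
\[
\mathcal A(\lambda_1)=\mathcal A(\lambda_2)=A,\qquad \mathcal A'(\lambda_1)\mathcal A'(\lambda_2)<0 .
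\]
\end{lem}
\proof
Let first $B=2$ and $m=0$. By Lemmata \ref{lem_out} and \ref{lem_in}, every small $\lambda$ gives a forward profile, and
\[
\mathcal A(\lambda)-2=\ell\big(\re(c_*\lambda^{-\gamma}Y_\gamma)\big)+o(\lambda^{1/2})=\lambda^{1/2}\big(c_1\cos(\omega\ln\lambda+\vartheta_1)+o(1)\big).
\]
Here $c_1\ne0$ by Lemma \ref{lem_nondeg}. By (\ref{in2}) this expansion may be differentiated with respect to $\ln\lambda$. So $\mathcal A-2$ has arbitrarily small zeros, and all sufficiently small zeros are simple. Fix two consecutive ones. The claim follows from smooth dependence on $(\lambda,B,m)$ and the implicit function theorem.
\qed

We now fix $m_0\in(0,\eta_0/2)$ by applying Lemma \ref{lem_back} with $\eta=\eta_0/2$. For the rest of the paper we let $0<m\le m_0$, and we fix a backward profile with limits $(A,B)$ to which Lemma \ref{lem_forw} applies.

\section{The linearized problem}
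In this section and the next, $p=(x,t)$ and $\rho(p)=|x|+|t|^{1/2}$.

\subsection{An unstable mode after the singular time}
Let $\mathcal P$ be the real Banach space of pairs $\Xi=(\Phi,\Gamma)$, consisting of a continuous radial function and a continuous radial vector field on $\R^3$, with norm
\[
\sup_y\big(\langle y\rangle^2|\Phi(y)|+\langle y\rangle|\Gamma(y)|\big),\qquad \langle y\rangle=1+|y|.
\]
Given $\kappa\ge0$, we associate with $\Xi$ the functions
\begin{equation}\label{ext}
\phi=t^{\kappa-1}\Phi(x/\sqrt t),\qquad g=t^{\kappa-1/2}\Gamma(x/\sqrt t),\qquad t>0 .
\end{equation}
They satisfy $\rho^2|\phi|+\rho|g|\le t^\kappa\|\Xi\|$. With $g$ standing for the gradient of the second unknown, the linearization of (\ref{lead}) with zero data at $t=0$ reads
\begin{equation}\label{mild}
\phi(t)=-\int_0^te^{(t-s)\Delta}\big\{\nabla\cdot(\phi\nabla\bar v+\bar ug)+2m\bar u\phi\big\}ds,\qquad g(t)=\int_0^t\nabla e^{(t-s)\Delta}\phi\,ds .
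\end{equation}

\begin{lem}\label{lem_mode}
For one of the two forward profiles belonging to $\lambda_1$ and $\lambda_2$, there are $\kappa>0$ and $\Xi=(\Phi,\Gamma)\in\mathcal P$ with $\Phi\not\equiv0$ such that (\ref{ext}) solves (\ref{mild}).
\end{lem}
\proof
For $\lambda\in[\lambda_1,\lambda_2]$, let $\cK_{\lambda,\kappa}\Xi$ be the value at $t=1$ of the right-hand sides in (\ref{mild}), formed with the profile $(U_\lambda,V_\lambda)$. By scaling, (\ref{mild}) is equivalent to $\Xi=\cK_{\lambda,\kappa}\Xi$.

For $2\le k\le4$ and $0<s<1$, the convolution of $(|x|+\sqrt s)^{-k}$ with a Gaussian of variance comparable to $1-s$ is at most $Cs^{-1/2}\langle y\rangle^{-k}$. So the two integrands defining $\cK_{\lambda,\kappa}\Xi$ are bounded by
\[
Cs^{\kappa-1/2}(1-s)^{-1/2}\|\Xi\|\,\langle y\rangle^{-3}\qquad\mbox{and}\qquad Cs^{\kappa-1/2}(1-s)^{-1/2}\|\Xi\|\,\langle y\rangle^{-2},
\]
respectively. Each gains one power of decay. The part of the integrals with $s$ near $1$ is small in norm, and the rest has bounded gradient. Hence $\cK_{\lambda,\kappa}$ is compact. The same bounds show that it is norm-continuous in $(\lambda,\kappa)$ and tends to zero as $\kappa\to\infty$.

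Put $\mathcal L_\lambda=I-\cK_{\lambda,0}$ and $\Xi_0=(e^\Delta|y|^{-2},0)\in\mathcal P$. We write Duhamel's formula for $(\bar u,\nabla\bar v)$, whose initial value is $(\mathcal A(\lambda)|x|^{-2},-Bx|x|^{-2})$, and differentiate it in $\lambda$. For $\Xi_\lambda=\partial_\lambda(U_\lambda,\nabla V_\lambda)$ this gives
\begin{equation}\label{tang}
\mathcal L_\lambda\Xi_\lambda=\mathcal A'(\lambda)\,\Xi_0 .
\end{equation}
The first component of $\Xi_\lambda$ equals $-2\lambda^{-3}$ at the origin.

We claim that the operator
\[
\mathcal B_\lambda(\Xi,c)=(\mathcal L_\lambda\Xi-c\,\Xi_0,\ \Phi(0))\qquad\mbox{on }\mathcal P\times\R
\]
is injective. Indeed, let $(\Xi,c)$ be in its kernel and take $\kappa=0$ in (\ref{ext}). Then $g=\nabla\psi$, where $\psi=\int_0^te^{(t-s)\Delta}\phi\,ds$ has the form $\Psi(x/\sqrt t)$. The pair $(\phi,\psi)$ is a smooth solution of the linearization of (\ref{lead}) for $t>0$. So $(\Phi,\Psi')$ solves the linearization of (\ref{volt}) with $B$ fixed and with $\Phi(0)=0$. Gronwall's lemma gives $\Xi=0$, and then $c=0$.

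As $\mathcal B_\lambda$ is a compact perturbation of the identity, it is invertible. Its Leray-Schauder index is therefore independent of $\lambda$.

Let $\lambda\in\{\lambda_1,\lambda_2\}$. If $\mathcal L_\lambda\Xi=0$, then by (\ref{tang}) and the claim, $(\Xi,0)$ is a multiple of $(\Xi_\lambda,\mathcal A'(\lambda))$. Since $\mathcal A'(\lambda)\ne0$, we get $\Xi=0$. So $\mathcal L_\lambda$ is invertible. By (\ref{tang}), the Schur complement of $\mathcal L_\lambda$ in $\mathcal B_\lambda$ is the number $-2\lambda^{-3}/\mathcal A'(\lambda)$. Block triangular factorization now yields
\[
\operatorname{ind}\mathcal B_\lambda=-\operatorname{sgn}\mathcal A'(\lambda)\cdot\operatorname{ind}\mathcal L_\lambda .
\]
The slopes at $\lambda_1$ and $\lambda_2$ have opposite signs, so $\operatorname{ind}\mathcal L_\lambda=-1$ at one of these points. For large $\kappa$, however, $I-\cK_{\lambda,\kappa}$ has index $1$. It must therefore have a nontrivial kernel for some $\kappa>0$. A kernel element with $\Phi\equiv0$ would have $\Gamma\equiv0$ by (\ref{mild}).
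\qed

From now on $(\bar u,\bar v)$ is given by (\ref{ss}), with the backward profile for $t<0$ and the forward profile from Lemma \ref{lem_mode} for $t>0$. The two profiles have the same limits. So $\bar u,\bar v,\nabla\bar v$ extend continuously to $\R^4\setminus\{0\}$, and
\begin{equation}\label{barb}
C^{-1}\rho^{-2}\le\bar u\le C\rho^{-2},\qquad|\nabla\bar v|\le C\rho^{-1},\qquad|\bar v+B\ln\rho|\le C .
\end{equation}
These bounds make $\bar u,\bar v$ continuous in time with values in $L^1_{\rm loc}(\R^3)$, and they make $\bar u\nabla\bar v$ and $\bar u^2$ locally integrable in $\R^4$. Hence (\ref{lead}) holds in $\mathcal D'(\R^4)$. By parabolic regularity, $(\bar u,\bar v)$ is smooth in $\R^4\setminus\{0\}$.

\subsection{Solvability across the singularity}
For $\alpha\in(0,1)$ let $X_\alpha$ be the space of measurable $h=(h_1,h_2,h_3):\R^4\to\R^3\times\R\times\R$ with
\[
\|h\|_\alpha=\big\|\rho^{-\alpha}\big(\rho^3|h_1|+\rho^4|h_2|+\rho^2|h_3|\big)\big\|_{L^\infty(\R^4)}<\infty .
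\]
Let $G$ be the heat kernel, extended by zero to $t\le0$. With convolutions taken in space-time, put
\[
\phi[h]=\nabla G*h_1+G*h_2,\qquad \psi[h](p)=\int_{\R^4}\big(G(p-p')-G(-p')\big)h_3(p')\,dp' ,
\]
where the first convolution includes a scalar product. In the sense of distributions,
\begin{equation}\label{heat}
(\partial_t-\Delta)\phi[h]=\nabla\cdot h_1+h_2,\qquad(\partial_t-\Delta)\psi[h]=h_3 .
\end{equation}

\begin{lem}\label{lem_pot}
We have $\rho^2|\phi[h]|+|\psi[h]|+\rho|\nabla\psi[h]|\le C\rho^\alpha\|h\|_\alpha$. On $\{\frac12\le\rho\le4\}$, the functions $\phi[h]$, $\psi[h]$ and $\nabla\psi[h]$ are H\"older continuous with exponent $\frac12$ for the distance $\rho(p-p')$, with constant at most $C\|h\|_\alpha$.
\end{lem}
\proof
Let $(k,j)$ be $(G,3)$ or $(\nabla G,4)$. By smoothness and homogeneity, $|k|\le C\rho^{-j}$ and
\[
|k(p)-k(p')|\le C\rho(p-p')^\theta\big(\rho(p)^{-j-\theta}+\rho(p')^{-j-\theta}\big),\qquad0\le\theta\le1 .
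\]
Moreover, $\rho^{-j}*\rho^{-l}\le C\rho^{5-j-l}$ whenever $j,l<5<j+l$. This gives the bounds for $\phi$ and $\nabla\psi=\nabla G*h_3$. It also gives the H\"older estimates, with $\theta=\frac12$ for these two functions and $\theta=1$ for $\psi$. To bound $\psi$ itself, use $\theta=1$ where $\rho(p')\ge2\rho(p)$ and $\theta=0$ elsewhere.
\qed

The linearization of (\ref{lead}) is thus encoded in the bounded operator
\[
\cM h=\big(-\phi[h]\nabla\bar v-\bar u\nabla\psi[h],\ -2m\bar u\phi[h],\ \phi[h]\big)\qquad\mbox{on }X_\alpha .
\]
We shall use the analytic Fredholm theorem \cite{St}. It states that if $K(z)$ is a holomorphic family of compact operators on a Banach space, with $z$ in a connected open set, and $I-K(z)$ is invertible for one $z$, then the inverse exists and is holomorphic outside a discrete set.

\begin{lem}\label{lem_inv}
For all $\alpha\in(0,1)$ outside a countable set, $I-\cM$ has a bounded inverse $\cR$ on $X_\alpha$. Moreover, $(\cR h)|_{t<0}$ depends only on $h|_{t<0}$.
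\end{lem}
\proof
Split $X_\alpha$ into the functions supported in $\{t\le0\}$ and those supported in $\{t\ge0\}$. Since $G$ vanishes for negative times, $\cM$ is block triangular: $(\cM h)|_{t<0}$ depends only on $h|_{t<0}$. It therefore suffices to invert $I-\cM_\pm$, where $\cM_\pm$ are the diagonal blocks. We fix one sign and complexify.

For $\Lambda\in(1,2)$ let
\[
\mathcal Dh=(\Lambda^3h_1,\Lambda^4h_2,\Lambda^2h_3)(\Lambda x,\Lambda^2t),\qquad S=\{1\le\rho<\Lambda,\ \pm t>0\}.
\]
By self-similarity, $\mathcal D$ commutes with $\cM_\pm$. Identify $h$ with the sequence $h^{(j)}=\mathcal D^jh|_S\in L^\infty(S)$, $j\in\mathbb Z$. Then $\|h\|_\alpha$ is equivalent to $\sup_j\Lambda^{-j\alpha}\|h^{(j)}\|_\infty$, uniformly in $\Lambda$. The integral operator $\cM_\pm$ becomes a convolution,
\[
(\cM_\pm h)^{(j)}=\sum_{k\in\mathbb Z}M_kh^{(j-k)} .
\]
By Lemma \ref{lem_pot} and the Arzel\`a-Ascoli theorem, each $M_k$ is compact on $L^\infty(S)$. Also, $\|M_k\|\le C_\beta\Lambda^{k\beta}$ for every $\beta\in(0,1)$. Hence
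\[
\hat M(z)=\sum_{k\in\mathbb Z}z^{-k}M_k,\qquad1<|z|<\Lambda,
\]
is a holomorphic family of compact operators. It describes the action of $\cM_\pm$ on functions with $\mathcal Dh=zh$.

Take $z=-\Lambda^{1/2}$ and such an $h$. Then $\|h\|_{1/2}\le C\|h^{(0)}\|_\infty$, and $\phi[h](\Lambda x,\Lambda^2t)$ is a negative multiple of $\phi[h](x,t)$. So on $S$, Lemma \ref{lem_pot} gives
\[
|\phi[h](x,t)|\le|\phi[h](x,t)-\phi[h](\Lambda x,\Lambda^2t)|\le C(\Lambda-1)^{1/4}\|h^{(0)}\|_\infty ,
\]
with $C$ independent of $\Lambda$. The same holds for $\nabla\psi[h]$. We can thus fix $\Lambda$ so close to $1$ that $\|\hat M(-\Lambda^{1/2})\|<1$.

By the analytic Fredholm theorem, for all but countably many $\alpha$ the inverse $(I-\hat M(z))^{-1}$ is holomorphic near the circle $|z|=\Lambda^\alpha$. Its Laurent coefficients $N_k$, defined by $(I-\hat M(z))^{-1}=\sum z^{-k}N_k$, then satisfy $\sum\Lambda^{-k\alpha}\|N_k\|<\infty$. Convolution with $(N_k)$ is the required two-sided inverse.
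\qed

We fix such an $\alpha$ with $\alpha<\min\{\frac12,2\kappa\}$, where $\kappa$ comes from Lemma \ref{lem_mode}. With $\phi,g$ from that lemma and $T>0$, define
\[
h_T=T^{\alpha/2-\kappa}\,\mathbf 1_{\{0<t<2T\}}\,\big(-\phi\nabla\bar v-\bar ug,\ -2m\bar u\phi,\ \phi\big).
\]
For $0<t<2T$ we have $T^{\alpha/2-\kappa}t^\kappa\le2^\kappa\rho^\alpha$. After multiplying $\Xi$ by a constant, we may therefore assume that $\|h_T\|_\alpha\le\frac12$ for all $T$. By (\ref{mild}),
\begin{equation}\label{hT}
h_T=\cM h_T\quad\mbox{for }t<2T,\qquad\qquad\phi[h_T](\sqrt Ty,T)=T^{\alpha/2-1}\Phi(y).
\end{equation}

\section{A family of singular solutions in $\Omega$}
We assume $x_0=0$, and we keep the names $u_*,v_*$ for $\chi u_*,\chi v_*$. Let $\delta\in(0,\frac14)$ satisfy $B_{2\delta}\subset\Omega$, let $0<T\le\delta^2$, and put $Q=\Omega\times(-T,T)$. Choose $\zeta\in C_0^\infty(B_\delta)$ with $0\le\zeta\le1$, $\zeta=1$ on $B_{\delta/2}$ and $|\nabla\zeta|\le C/\delta$. Put $\zeta_1(x)=\zeta(2x)$. Until the end of the proof of Lemma \ref{lem_fix}, $C$ is independent of $\delta$ and $T$, and $C(\delta)$ is independent of $T$.

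The unknowns are $h\in X_\alpha$ and functions $u^o,v^o$ with $u^o,v^o,\nabla v^o\in C^0(\bar Q)$. They range over the complete metric space $\mathcal S$ given by
\[
\|h\|_\alpha\le1,\qquad\|u^o-u_*\|_\infty+\|v^o-v_*\|_\infty+\|\nabla(v^o-v_*)\|_\infty\le\tfrac12\min\{1,\inf u_*,\inf v_*\},
\]
with the sum of these norms as distance. We set
\begin{equation}\label{ansatz}
\begin{array}{c}
u^i=\bar u+\phi[h],\qquad v^i=\bar v+\psi[h],\\[1mm]
\displaystyle u=\zeta u^i+u^o,\qquad v=\zeta v^i+v^o,\qquad w=w_0\exp\Big(-\frac1\chi\int_{-T}^tv\Big).
\end{array}
\end{equation}
The first two equations of (\ref{sys2}) read $(\partial_t-\Delta)u=\nabla\cdot J+R$ and $(\partial_t-\Delta)v=S$, where
\[
\cT=(J,R,S)=\big(-u\nabla v-\xi u\nabla w,\ -mu^2+\mu u(1-w),\ u-v\big).
\]
The corresponding triple for (\ref{lead}) is $\bar\cT=(-\bar u\nabla\bar v,-m\bar u^2,\bar u)$. Define
\[
\cE=\mathbf 1_{\{|t|<T\}}\,\zeta_1\,(\cT-\bar\cT-\cM h),\qquad (J^i,R^i,S^i)=\bar\cT+\cM h+\cE,
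\]
and
\begin{gather*}
F_1=J-\zeta J^i+2u^i\nabla\zeta,\qquad F_2=R-\zeta R^i+J^i\cdot\nabla\zeta-u^i\Delta\zeta,\\
F_3=S-\zeta S^i+2\nabla\zeta\cdot\nabla v^i+v^i\Delta\zeta .
\end{gather*}
Let $e^{t\Delta_N}$ be the Neumann heat semigroup in $\Omega$. For $\tau\in[-1,1]$ we consider the fixed point problem
\begin{equation}\label{fix}
\begin{aligned}
h&=\cR\cE+\tau h_T,\\
u^o(t)&=e^{(t+T)\Delta_N}u_*+\int_{-T}^te^{(t-s)\Delta_N}(\nabla\cdot F_1+F_2)\,ds,\\
v^o(t)&=e^{(t+T)\Delta_N}v_*+\int_{-T}^te^{(t-s)\Delta_N}F_3\,ds .
\end{aligned}
\end{equation}
Here $e^{t\Delta_N}\nabla\cdot$ is understood as minus the adjoint of $\nabla e^{t\Delta_N}$. This corresponds to the no-flux condition.

\begin{lem}\label{lem_fix}
If $\delta$ is small and $T<T_0(\delta)$, then for each $\tau\in[-1,1]$ problem (\ref{fix}) has a unique solution in $\mathcal S$. The corresponding triples $(u_\tau,v_\tau,w_\tau)$ from (\ref{ansatz}) solve (\ref{sys2}) in $Q$ with no-flux conditions, in the sense of distributions. They coincide for $t<0$, while the functions $u_\tau(\cdot,T)$ are pairwise distinct.
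\end{lem}
\proof
On $B_{\delta/2}\times(-T,T)$ we have $\zeta=1$ and $\rho\le2\delta$. There, (\ref{barb}) and Lemma \ref{lem_pot} give
\[
|u|\le C\rho^{-2},\qquad|\nabla v|\le C\rho^{-1},\qquad|v|\le C|\ln\rho| .
\]
The last two bounds are integrable in time, uniformly in $x$, because $\rho\ge|t|^{1/2}$. Hence $|w|+|\nabla w|\le C$. Writing $\phi=\phi[h]$ and $\psi=\psi[h]$, the three components of $\cT-\bar\cT-\cM h$ on this set are
\begin{align*}
-(\phi+u^o)\nabla(\psi+v^o)-u^o\nabla\bar v-\bar u\nabla v^o-\xi u\nabla w&=O(\rho^{2\alpha-3}),\\
-m(\phi+u^o)^2-2m\bar uu^o+\mu u(1-w)&=O(\rho^{2\alpha-4}),\\
u^o-v&=O(\rho^{2\alpha-2}),
\end{align*}
where we used $\alpha<\frac12$. The same computation applies to differences, since $w$ and $\nabla w$ are Lipschitz functions of the unknowns. So $\cE:\mathcal S\to X_\alpha$ has norm and Lipschitz constant at most $C\delta^\alpha$.

The functions $F_1,F_2,F_3$ vanish for $|x|<\delta/4$, where $\zeta=\zeta_1=1$. As maps from $\mathcal S$ to $L^\infty(Q)$, they therefore have norm and Lipschitz constant at most $C(\delta)$. The standard smoothing estimates \cite[Lemma 1.3]{W10b} imply, for $t\le1$,
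\[
\|e^{t\Delta_N}\nabla\cdot F\|_\infty\le Ct^{-3/4}\|F\|_\infty,\qquad\|\nabla e^{t\Delta_N}F\|_\infty\le Ct^{-3/4}\|F\|_\infty .
\]
Together with (\ref{init}), these show that the last two lines of (\ref{fix}) differ from $(u_*,v_*)$ by at most $C(\delta)T^{1/4}$, with Lipschitz constant at most $C(\delta)T^{1/4}$. Choosing first $\delta$ and then $T$ small, we obtain a contraction of $\mathcal S$ with constant $\frac12$. Since $\|h_T\|_\alpha\le\frac12$, the fixed points for $\tau$ and $\tau'$ have distance at most $|\tau-\tau'|$.

At a fixed point, (\ref{hT}) gives $h=\cM h+\cE$ for $t<2T$. Thus $(J^i,R^i,S^i)=\bar\cT+h$, and (\ref{heat}) yields
\[
(\partial_t-\Delta)u^i=\nabla\cdot J^i+R^i,\qquad(\partial_t-\Delta)v^i=S^i .
\]
Consequently,
\begin{align*}
(\partial_t-\Delta)(\zeta u^i)&=\nabla\cdot(\zeta J^i-2u^i\nabla\zeta)+\zeta R^i-J^i\cdot\nabla\zeta+u^i\Delta\zeta,\\
(\partial_t-\Delta)(\zeta v^i)&=\zeta S^i-2\nabla\zeta\cdot\nabla v^i-v^i\Delta\zeta .
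\end{align*}
Adding the equations for $u^o$ and $v^o$, we obtain (\ref{sys2}).

By Lemma \ref{lem_inv}, the restriction to $t<0$ of the right-hand side of (\ref{fix}) depends only on the restriction of the unknowns to $t<0$. It does not depend on $\tau$, because $h_T$ vanishes there. So the Picard iterates starting from $(0,u_*,v_*)$, and hence their limits, are independent of $\tau$ for $t<0$.

Finally, fix $y_0$ with $\Phi(y_0)\ne0$ and let $p_0=(\sqrt Ty_0,T)$. For small $T$ we have $\zeta(\sqrt Ty_0)=1$. By (\ref{fix}), (\ref{hT}), Lemma \ref{lem_pot} and the Lipschitz bounds above,
\[
\big|u_\tau(p_0)-u_{\tau'}(p_0)-(\tau-\tau')T^{\alpha/2-1}\Phi(y_0)\big|\le\big(C\delta^\alpha T^{\alpha/2-1}+1\big)|\tau-\tau'| .
\]
If $\delta$ and $T$ are small, this forces $u_\tau(p_0)\ne u_{\tau'}(p_0)$ for $\tau\ne\tau'$.
\qed

\begin{lem}\label{lem_reg}
For small $\delta$, the functions $u=u_\tau$ and $v=v_\tau$ are positive, and $u(\cdot,-T),v(\cdot,-T)\in C^\infty(\bar\Omega)$. The solution is classical in $\bar Q\setminus(\{0\}\times[0,T])$, and $u,\nabla u,v,\nabla v,D^2v$ are continuous in $\bar Q\setminus\{(0,0)\}$. The bounds (\ref{bounds}) hold with $\rho=|x|+|t|^{1/2}$, and $|D^2w|\le C(1+|\ln|x||)$.
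\end{lem}
\proof
For $|x|\le\delta$ and small $\delta$, (\ref{barb}) and Lemma \ref{lem_pot} give $u^i\ge\frac12\bar u$ and $v^i>0$. Moreover, $u^o\ge\frac12\inf u_*$ and $v^o\ge\frac12\inf v_*$. This proves positivity and the two-sided bound for $u$. The bounds for $\nabla v$ and $\nabla w$ were obtained in the previous proof.

For $t<-T$ we have $h=\cM h$. So $(\phi[h],\psi[h])$ solves the linearization of (\ref{lead}) there, which has smooth coefficients. Interior estimates on backward cylinders show that this pair is smooth up to $t=-T$. Hence the initial data
\begin{equation}\label{data}
u(\cdot,-T)=u_*+\zeta u^i(\cdot,-T),\qquad v(\cdot,-T)=v_*+\zeta v^i(\cdot,-T)
\end{equation}
are smooth and have vanishing normal derivatives.

The remaining claims follow from the linear theory in \cite{Lie}. Since the $F_j$ are bounded, $u^o,v^o,\nabla v^o$ are H\"older continuous in $\bar Q$. Rescale a cylinder around a point $p\ne0$, of radius a small multiple of $\rho(p)$, to unit size. By Lemma \ref{lem_pot} and scaling, $\rho(p)^2u$, $v-v(p)$ and $\rho(p)\nabla v$ are then bounded in a H\"older norm, uniformly in $p$. Schauder estimates for the second equation give $|D^2v|+|v_t|\le C\rho^{-2}$, with corresponding H\"older bounds.

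Integrating in time, we find $|D^2w|\le C(1+|\ln|x||)$. In addition, $|\nabla w_t|\le C|t|^{-1/2}$. So $\nabla w$ is H\"older continuous in $\bar Q$, and $\rho(p)^3J$ is uniformly H\"older continuous on the rescaled cylinders. Schauder estimates in divergence form yield the continuity of $\nabla u$ and the bound $|\nabla u|\le C\rho^{-3}$. Outside $\{0\}\times[0,T]$, the matrix $D^2w$ is locally H\"older continuous, so $u$ is a classical solution there. Near $\pO$ and near $t=-T$ we use the corresponding boundary estimates, noting that $\partial_\nu w=0$ and $J\cdot\nu=0$.
\qed

\section{Non-uniqueness. Proof of Theorem \ref{theo1}}
We return to the variables of (\ref{sys}). It remains to extend the solutions to all times. The following argument adapts that of \cite{Lan} to the presence of $w$.

\begin{lem}\label{lem_weak}
Let $n=3$, $\chi,\mu>0$ and $\xi\ge0$. Let $u_0\in C^0(\bar\Omega)$ be positive, and let $v_0\in W^{1,2}(\Omega)$ and $w_0\in W^{2,2}(\Omega)$ be nonnegative with $\partial_\nu w_0=0$. Then (\ref{sys})-(\ref{bc}) has a global weak solution.
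\end{lem}
\proof
Regularize the data by $e^{\eta\Delta_N}$, and replace the source $u$ in the second equation by $u/(1+\eta u)$. This source is bounded. So $\nabla v$, and then $\nabla w$ and $u$, remain bounded on bounded time intervals, and the local classical solution is global.

The following bounds on $(0,t_0)$ are uniform in $\eta$. Integrating the first equation bounds $u$ in $L^2(\Omega\times(0,t_0))$. The second equation then bounds $v$ in $L^\infty(W^{1,2})\cap L^2(W^{2,2})$ and $v_t$ in $L^2(L^2)$. Thus $\int_0^tv$ is nonnegative and bounded in $L^\infty(W^{2,2})$. As $W^{2,2}\hookrightarrow W^{1,4}\cap L^\infty$, the formula for $w$ bounds it in $L^\infty(W^{2,2})$. Next,
\begin{align*}
\frac d{dt}\io u\ln u+\io\frac{|\nabla u|^2}u&=-\io u(\chi\Delta v+\xi\Delta w)+\mu\io u(1+\ln u)(1-u-w)\\
&\le\io u^2+\io(\chi\Delta v+\xi\Delta w)^2-\frac\mu2\io u^2\ln(1+u)+C .
\end{align*}
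This gives all the bounds in (\ref{class}). It follows that $u$ is bounded in $L^{4/3}(W^{1,4/3})$, and that $u_t$ is bounded in $L^1((W^{3,2})^*)$.

By the Aubin-Lions lemma, along a subsequence $u$ converges almost everywhere and $v$ converges in $L^2(W^{1,2})$. The bound on $u^2\ln(1+u)$ and Vitali's theorem give convergence of $u$ in $L^2(L^2)$. Finally, $w$ converges in $L^2(L^2)$, and $\nabla w$ converges weakly in that space. We may therefore pass to the limit in every term.
\qed

\noindent{\sc Proof} of Theorem \ref{theo1}.\quad
Take the solutions from Lemmata \ref{lem_fix} and \ref{lem_reg}, divide their first two components by $\chi$, and shift time by $T$. They solve (\ref{sys})-(\ref{bc}) on $[0,2T]$ with common smooth positive data $u_0,v_0$, and they have properties (i)--(iii).

By (\ref{data}), the differences $u_0-u_*$ and $v_0-v_*$ are supported in $B_\delta(x_0)$. With $C$ independent of $\delta$ and $T$, they satisfy
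\[
|u_0-u_*|\le\frac C{|x-x_0|^2},\qquad|v_0-v_*|+|\nabla(v_0-v_*)|\le\frac C{|x-x_0|}+\frac{C|\ln\delta|}\delta .
\]
Since $q<\frac32$, (\ref{close}) holds for small $\delta$.

By (\ref{bounds}), the functions $u_\tau^2$, $|\nabla\sqrt{u_\tau}|^2$ and $|D^2v_\tau|^2$ are $O(\rho^{-4})$. Moreover, $u_\tau\le C|x-x_0|^{-2}$, $|\nabla v_\tau|\le C|x-x_0|^{-1}$ and $|D^2w_\tau|\le C(1+|\ln|x-x_0||)$. So each solution belongs to the class (\ref{class}) on $(0,2T)$ and satisfies the weak formulation there. Its value at time $2T$ is admissible in Lemma \ref{lem_weak}. Continuing it from that time by this lemma, we obtain the required global weak solutions.
\qed

\begin{thebibliography}{99}\small
\bibitem{ABC} {\sc Albritton, D., Bru\'e, E., Colombo, M.:} {\it Non-uniqueness of Leray solutions of the forced Navier-Stokes equations.} Ann. of Math. {\bf 196}, 415-455 (2022)
\bibitem{ABC2} {\sc Albritton, D., Bru\'e, E., Colombo, M.:} {\it Gluing non-unique Navier-Stokes solutions.} Ann. PDE {\bf 9} (2023)
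\bibitem{Cao} {\sc Cao, X.:} {\it Boundedness in a three-dimensional chemotaxis-haptotaxis model.} Z. Angew. Math. Phys. {\bf 67} (2016)
\bibitem{CL05} {\sc Chaplain, M.A.J., Lolas, G.:} {\it Mathematical modelling of cancer cell invasion of tissue: the role of the urokinase plasminogen activation system.} Math. Models Methods Appl. Sci. {\bf 15}, 1685-1734 (2005)
\bibitem{CL06} {\sc Chaplain, M.A.J., Lolas, G.:} {\it Mathematical modelling of cancer invasion of tissue: dynamic heterogeneity.} Netw. Heterog. Media {\bf 1}, 399-439 (2006)
\bibitem{CX} {\sc Chen, Y., Xiang, T.:} {\it Global solvability, regularity and exponential convergence in a quasilinear chemotaxis-haptotaxis system with mostly repulsive signal production.} arXiv:2611.22930
\bibitem{CZ} {\sc Collot, C., Zhang, K.:} {\it On the stability of Type I self-similar blowups for the Keller-Segel system in three dimensions and higher.} arXiv:2406.11358
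\bibitem{DPW} {\sc D\'avila, J., del Pino, M., Wei, J.:} {\it Singularity formation for the two-dimensional harmonic map flow into $S^2$.} Invent. Math. {\bf 219}, 345-466 (2020)
\bibitem{FM} {\sc Fila, M., Mizoguchi, N.:} {\it Multiple continuation beyond blow-up.} Differential Integral Equations {\bf 20}, 671-680 (2007)
\bibitem{Fu} {\sc Fuest, M.:} {\it Approaching optimality in blow-up results for Keller-Segel systems with logistic-type dampening.} NoDEA {\bf 28} (2021)
\bibitem{GV} {\sc Galaktionov, V.A., V\'azquez, J.L.:} {\it Continuation of blowup solutions of nonlinear heat equations in several space dimensions.} Comm. Pure Appl. Math. {\bf 50}, 1-67 (1997)
\bibitem{HMV} {\sc Herrero, M.A., Medina, E., Vel\'azquez, J.J.L.:} {\it Self-similar blow-up for a reaction-diffusion system.} J. Comput. Appl. Math. {\bf 97}, 99-119 (1998)
\bibitem{JS} {\sc Jia, H., \v Sver\'ak, V.:} {\it Are the incompressible 3d Navier-Stokes equations locally ill-posed in the natural energy space?} J. Funct. Anal. {\bf 268}, 3734-3766 (2015)
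\bibitem{Jiang} {\sc Jiang, J.:} {\it An explicit logistic damping criterion for boundedness in a fully parabolic Keller-Segel system.} arXiv:2608.03869
\bibitem{Kon} {\sc Kondrat'ev, V.A.:} {\it Boundary value problems for elliptic equations in domains with conical or angular points.} Trudy Moskov. Mat. Obshch. {\bf 16}, 209-292 (1967)
\bibitem{Lan} {\sc Lankeit, J.:} {\it Eventual smoothness and asymptotics in a three-dimensional chemotaxis system with logistic source.} J. Differential Equations {\bf 258}, 1158-1191 (2015)
\bibitem{Lie} {\sc Lieberman, G.M.:} {\it Second Order Parabolic Differential Equations.} World Scientific (1996)
\bibitem{LWZ} {\sc Liu, J., Wang, Y., Zhou, T.:} {\it Finite time blowup for Keller-Segel equation with logistic damping in three dimensions.} Preprint (2025); see also Y. Wang, arXiv:2604.16842
\bibitem{LSV} {\sc Luckhaus, S., Sugiyama, Y., Vel\'azquez, J.J.L.:} {\it Measure valued solutions of the 2D Keller-Segel system.} Arch. Ration. Mech. Anal. {\bf 206}, 31-80 (2012)
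\bibitem{NWZ} {\sc Nguyen, V.T., Wang, Z.-A., Zhang, K.:} {\it Infinitely many self-similar blow-up profiles for the Keller-Segel system in dimensions 3 to 9.} arXiv:2503.02263
\bibitem{OTYM} {\sc Osaki, K., Tsujikawa, T., Yagi, A., Mimura, M.:} {\it Exponential attractor for a chemotaxis-growth system of equations.} Nonlinear Anal. {\bf 51}, 119-144 (2002)
\bibitem{SW} {\sc Souplet, Ph., Weissler, F.B.:} {\it Regular self-similar solutions of the nonlinear heat equation with initial data above the singular steady state.} Ann. Inst. H. Poincar\'e Anal. Non Lin\'eaire {\bf 20}, 213-235 (2003)
\bibitem{St} {\sc Steinberg, S.:} {\it Meromorphic families of compact operators.} Arch. Ration. Mech. Anal. {\bf 31}, 372-379 (1968)
\bibitem{TZK} {\sc Tang, H., Zheng, J., Ke, Y.:} {\it Eventual smoothness and sharp asymptotics in a four-dimensional Keller-Segel system with quadratic logistic degradation.} arXiv:2611.40676
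\bibitem{Tao} {\sc Tao, Y.:} {\it Boundedness in a two-dimensional chemotaxis-haptotaxis system.} arXiv:1407.7382
\bibitem{W10} {\sc Winkler, M.:} {\it Boundedness in the higher-dimensional parabolic-parabolic chemotaxis system with logistic source.} Comm. Partial Differential Equations {\bf 35}, 1516-1537 (2010)
\bibitem{W10b} {\sc Winkler, M.:} {\it Aggregation vs. global diffusive behavior in the higher-dimensional Keller-Segel model.} J. Differential Equations {\bf 248}, 2889-2905 (2010)
\bibitem{W13} {\sc Winkler, M.:} {\it Finite-time blow-up in the higher-dimensional parabolic-parabolic Keller-Segel system.} J. Math. Pures Appl. {\bf 100}, 748-767 (2013)
\end{thebibliography}
\end{document}
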